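\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\keywords{Monogenicity, random polynomials, unit equations, interpolation determinants}
\subjclass[2020]{Primary: 11R04, 11R45. Secondary: 11D57, 11J68}

\begin{document}
\title{Monogenic fields defined by random polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

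\begin{abstract}
Let $n\geq 3$ and order the monic polynomials $f\in\Z[x]$ of degree $n$ by height. We prove unconditionally that the density of those $f$ for which $\Q[x]/(f)$ is a monogenic number field exists and equals $\zeta(n(n+1)/2-1)/\zeta(2)$, with a power-saving error term. The main step is to show that for almost all $f$, every element of $\Z[x]/(f)$ that generates a subring of small index has the form $a+bx$.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a number field with ring of integers $\cO_K$. One says that $K$ is monogenic when $\cO_K$ is generated as a ring by one element. Dedekind found the first field without this property, and Hasse asked for a characterization of the fields that have it. Gy\H{o}ry showed that monogenicity is decidable for any given field; see \cite{EG17,Gaa19} for accounts of the theory. In this paper we determine the probability that a root of a random monic integer polynomial generates a monogenic field.

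Fix $n\geq 3$ and put $r=n(n+1)/2$. For $f=x^n+a_1x^{n-1}+\cdots+a_n$, let $H(f)=\max_i|a_i|^{1/i}$ be its height and $\Delta(f)$ its discriminant. The set
$$\cP(X)=\{\text{monic $f\in\Z[x]$ of degree $n$ with $H(f)<X$}\}$$
has $2^nX^r+O(X^{r-1})$ elements. For irreducible $f$ we write $\alpha$ for a root and $K_f=\Q(\alpha)$. We call $f$ \emph{maximal} if it is irreducible and $\Z[\alpha]=\cO_{K_f}$. Lenstra predicted that the maximal polynomials have density $1/\zeta(2)$. For the ordering above, this was proved in \cite[Theorems~1.2 and 1.5]{BSW22}; the error term in (a) is stated in Section~1 of that paper.

\begin{theorem}[Bhargava--Shankar--Wang]\label{thm:BSW}
Let $\epsilon>0$.
\begin{itemize}
\item[(a)] There are $\zeta(2)^{-1}2^nX^r+O_\epsilon(X^{r-1/5+\epsilon})$ maximal polynomials in $\cP(X)$.
\item[(b)] The number of $f\in\cP(X)$ such that $m^2\mid\Delta(f)$ for some square-free $m>Y$ is $O_\epsilon(X^{r+\epsilon}Y^{-1/2}+X^{r-1/5+\epsilon})$.
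\end{itemize}
\end{theorem}

Hence $K_f$ is monogenic for at least $60.79\%$ of all $f$. For the remaining $f$, the ring $\cO_{K_f}$ could still have a generator unrelated to $\alpha$. Local obstructions exclude this for some of them, but to our knowledge the density was not known to exist for any $n\geq 3$. Our main result settles the question in every degree:

\begin{theorem}\label{thm:density}
There exists $\eta>0$ depending only on $n$ such that
$$|\{f\in\cP(X):\ \text{$f$ is irreducible, $K_f$ is monogenic}\}|=\frac{\zeta(r-1)}{\zeta(2)}\,2^nX^r+O(X^{r-\eta}).$$
\end{theorem}

\begin{remark}
The density is about $63.04\%$ for $n=3$ and $60.91\%$ for $n=4$. For $n=2$ the formula gives $1$, as it should. The factor $\zeta(r-1)$ counts the polynomials $b^nF((x-a)/b)$ with $F$ maximal. Thus the theorem says that almost every polynomial not of this form defines a non-monogenic field, whether or not there is a local obstruction.
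\end{remark}

We deduce Theorem~\ref{thm:density} from the following:

\begin{theorem}\label{thm:gap}
There exists $\delta>0$ depending only on $n$ such that all but $O(X^{r-\delta})$ of the polynomials $f\in\cP(X)$ are irreducible and have the following property: every $\beta\in\Z[\alpha]$ with $[\Z[\alpha]:\Z[\beta]]\leq X^{\delta}$ lies in $\Z+\Z\alpha$.
\end{theorem}

\begin{remark}
The case of index $1$ shows that for almost every maximal $f$, the only generators of $\cO_{K_f}$ are the elements $\pm\alpha+a$ with $a\in\Z$. This confirms, for the ordering by height, an expectation recorded in \cite{Sia20}. For Theorem~\ref{thm:density} we need the larger indices, since we must compare generators of different orders.
\end{remark}

Several related results should be mentioned. Alp\"oge, Bhargava, and Shnidman \cite{ABS20} proved that a positive proportion of cubic fields, ordered by discriminant, are not monogenic despite having no local obstruction. For families with many Eisenstein primes, such as $x^n-m$, Nguyen-Dang \cite{ND26} obtained density results from obstructions at those primes. B\'erczes, Evertse, and Gy\H{o}ry \cite{BEG13} studied orders with several generators inside a fixed field.

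When the field varies, the difficulty is the possible size of a generator. The bounds coming from linear forms in logarithms only give $\exp(X^{O(1)})$, so counting the candidates is hopeless. The same difficulty arises in counting elliptic curves by discriminant, where Chan and Koymans \cite{CK26} treat a polynomial range unconditionally and use the ABC Conjecture beyond it.

Here is an outline of the proof of Theorem~\ref{thm:gap}. We vary $f$ in a short segment $f+\tau$ with $|\tau|\leq X^\gamma$. Following Siegel's classical reduction, an element of small index gives a number $\lambda_\tau$ in the splitting field of $f+\tau$ whose conjugates are unusually close to $0$, $1$, and $\infty$. If this happens for enough $\tau$, a determinant argument forces the $\lambda_\tau$ to be interpolated by a function of low degree on the Galois closure of $f:\bP^1\to\bP^1$. For large heights we interpolate with high multiplicity and contradict the Riemann--Hurwitz formula. For small heights the function gives a unit on the curve, and its values contradict a lower bound for the height.

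Determinants on short intervals go back to Bombieri--Pila \cite{BP89} and, with rational functions, to Huxley \cite{Hux94}. Interpolation determinants in transcendence theory are due to Laurent \cite{Lau94}. The use of Pad\'e approximation to get Roth-type bounds for values of algebraic functions appears in the work of Chudnovsky \cite{Chu83}. Our use of Riemann--Hurwitz is the mechanism behind the Mason--Stothers theorem \cite{Mas84}.

Throughout, implied constants depend only on $n$ unless indicated otherwise, and $X$ is large in terms of all fixed parameters.

\section{The splitting curve of a pencil}\label{sec:curve}
Put $g=n!$. For a monic $f\in\Z[x]$ of degree $n$, let $R$ be the quotient of $\Z[t,x_1,\ldots,x_n]$ by the relations
$$(x-x_1)\cdots(x-x_n)=f(x)+t.$$
It is classical that $R$ is free over $\Z[t]$, with basis the $g$ monomials $x^e=x_1^{e_1}\cdots x_n^{e_n}$ where $0\leq e_i\leq n-i$. Repeated use of Vandermonde's formula gives
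\begin{equation}\label{eq:basis}
\det\bigl(\sigma(x^e)\bigr)_{\sigma\in S_n,\,e}^2=\Delta(f+t)^{g/2},\qquad E:=\sum_e|e|=\frac{gn(n-1)}{4}.
\end{equation}
Let $V_D$ be the $\C$-span of the $t^ax^e$ with $0\leq a<D$. We write $\partial=d/dt$ and
$$\rho=\frac{x_1-x_2}{x_1-x_3},\qquad \cD(f)=\Delta(f)\cdot\operatorname{disc}_t\Delta(f+t).$$
The quantity $\cD(f)$ is a polynomial in the coefficients of $f$, and it is non-zero at $x^n-x$. The same definitions apply to $f\in\R[x]$, with $\R$ in place of $\Z$.

Suppose $\cD(f)\neq 0$, so that $f$ has $n-1$ distinct critical values. The monodromy group of $f$ is then transitive and generated by transpositions. Hence it is $S_n$ and $R\otimes\C$ is a domain. The spectrum of $R\otimes\C$ is cut out in $\C^n$ by fixing the first $n-1$ power sums of the $x_i$. Since $f+t$ always has at least $n-1$ distinct roots, the Jacobian criterion shows that this curve is smooth.

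Let $\cC$ be its smooth completion. The map $t:\cC\to\bP^1$ has degree $g$ and at most $n$ branch points, so $\cC$ has genus $O(1)$. Let $Z$ be the polar divisor of $t$. Expanding a function in the basis $x^e$ by Cramer's rule and letting $t\to\infty$, we find an integer $c_0=c_0(n)$ such that
\begin{equation}\label{eq:degree}
G\in H^0(\cC,kZ)\ \Longrightarrow\ G,\ (x_1-x_2)G,\ (x_1-x_3)G\in V_{k+c_0}.
\end{equation}

The first lemma turns the vanishing of determinants into the existence of an interpolating function. Constant maps to $\bP^1$ are allowed and have degree $0$.

\begin{lemma}\label{lem:interpolation}
Suppose $\cD(f)\neq 0$. Let $S$ be a finite set of points of $\cC$ at which $t$ is finite and $\Delta(f+t)\neq 0$. Let $\lambda_P\in\C$ for $P\in S$, and let $N,D\geq 1$. Suppose that the linear functionals
\begin{equation}\label{eq:functionals}
(A,B)\longmapsto \partial^i(A-\lambda_P\rho B)(P)\qquad (P\in S,\ 0\leq i<N)
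\end{equation}
on $V_D\oplus V_D$ are linearly dependent. Then there is a morphism $\varphi:\cC\to\bP^1$ over $\C$ such that
$$\sum_{P\in S}\nu_P-\deg\varphi\geq gD-O(1).$$
Here $\nu_P=0$ if $\varphi(P)\neq\lambda_P$, and $\nu_P=\min\{N,\operatorname{ord}_P(\varphi-\lambda_P)\}$ otherwise.
\end{lemma}

\begin{proof}
Let $\cE\subset\cO_\cC^2$ be the sheaf of pairs $(A_0,B_0)$ such that $A_0-\lambda_PB_0$ vanishes to order at least $N$ at each $P\in S$. It is a vector bundle of rank $2$ and degree $-N|S|$. Put $k=D-c_0$.

Suppose $H^1(\cC,\cE(kZ))=0$. Then the first $N$ Taylor coefficients of $A_0-\lambda_PB_0$ at all $P\in S$ can be prescribed arbitrarily, with $A_0,B_0\in H^0(\cC,kZ)$. By \eqref{eq:degree}, the functions $A=(x_1-x_2)A_0$ and $B=(x_1-x_3)B_0$ lie in $V_D$, and
$$A-\lambda_P\rho B=(x_1-x_2)(A_0-\lambda_PB_0).$$
At $P$, the function $x_1-x_2$ is a unit and $t-t(P)$ is a local parameter. So the functionals \eqref{eq:functionals} are independent, contrary to our assumption.

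By Serre duality there is therefore a non-zero map from $\cE(kZ)$ to the canonical bundle. Write its kernel as $\cL(kZ)$, where $\cL\subset\cE$ is a line bundle. Comparing degrees gives
$$\deg\cL\geq gk-N|S|-O(1).$$
The saturation of $\cL$ in $\cO_\cC^2$ is the pullback of $\cO(-1)$ under a morphism $\varphi=A_0/B_0$, where $(A_0,B_0)$ is a local generator. Since $\cL\subset\cE$, the colength of $\cL$ in its saturation at $P\in S$ is at least $N-\nu_P$. Hence $\deg\cL\leq-\deg\varphi-N|S|+\sum_P\nu_P$, and the lemma follows.
\end{proof}

For $f\in\cP(X)$ put $\tilde f(x)=X^{-n}f(Xx)$; its coefficients lie in $[-1,1]$. Next we show that the values of a unit of bounded degree cannot differ much in size.

\begin{lemma}\label{lem:units}
For every $k\geq 1$ there is $c_1=c_1(n,k)>0$ with the following property. Let $f\in\cP(X)$ with $\cD(f)\neq0$, and let $U$ be a unit of $R\otimes\Q$ of degree at most $k$ as a function on $\cC$. Then
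$$|U(P)/U(P')|\ll_k|\cD(\tilde f)|^{-c_1}$$
for all points $P,P'$ at which $|t|\leq X^n$.
\end{lemma}

\begin{proof}
For a monic real polynomial $F$ of degree $n$ with coefficients in $[-1,1]$, let $R_F$ be the corresponding real algebra. Give it the Euclidean norm for which the $t^ax^e$ are orthonormal. Let $\mu(F)$ be the minimum of $\|AB\|$ over all real $A,B\in V_{k+c_0}$ of norm $1$. The multiplication table of $R_F$ depends polynomially on $F$, so $\mu$ is continuous and semialgebraic. If $\cD(F)\neq0$ then $R_F$ is a domain and $\mu(F)>0$. \L ojasiewicz's inequality \cite[Corollary~2.6.7]{BCR98} now gives $\mu(F)\gg_k|\cD(F)|^{c_1}$ for some $c_1>0$.

Dividing $x_i$ by $X$ and $t$ by $X^n$ identifies $R\otimes\R$ with $R_{\tilde f}$. By \eqref{eq:degree}, both $U$ and $U^{-1}$ lie in $V_{k+c_0}$. The rescaled coordinates of $P$ and $P'$ are bounded. Therefore
$$|U(P)U^{-1}(P')|\ll_k\|U\|\,\|U^{-1}\|\leq 1/\mu(\tilde f).\qedhere$$
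\end{proof}

To recognize such a unit from its values we use:

\begin{lemma}\label{lem:polynomial}
Let $k\geq1$ and $\epsilon>0$ be fixed. Suppose $\psi\in\Q(t)$ has degree at most $k$ and takes integer values of absolute value at most $X^k$ at more than $X^\epsilon$ integers in $[-X,X]$. If $X$ is large, then $\psi$ is a polynomial.
\end{lemma}

\begin{proof}
Suppose $\psi=p/q$ in lowest terms with $\deg q\geq1$. Among pairs of polynomials of degrees at most $\deg p$ and $\deg q$, the linear equations $p(\tau)=\psi(\tau)q(\tau)$ at $2k+1$ of the given integers determine $(p,q)$ up to a scalar. By Cramer's rule we may take $p,q\in\Z[t]$ with coefficients of size $X^{O_k(1)}$. At each given integer $\tau$ we have $q(\tau)\mid p(\tau)$. So $q(\tau)$ divides the resultant of $p$ and $q$, a non-zero integer of size $X^{O_k(1)}$. By the divisor bound this is possible for only $X^{o(1)}$ integers $\tau$.
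\end{proof}

\section{Elements of small index}\label{sec:index}
In this section $0<\delta\leq1/100$ and $0<\gamma\leq 1/4$ are constants to be chosen, and $\ell=\log X$. Call $f\in\cP(X)$ \emph{regular} if $|\cD(\tilde f)|\geq X^{-\delta}$. Given a regular $f$, call an integer $\tau$ with $|\tau|\leq X^\gamma$ \emph{exceptional} if $f+\tau$ has Galois group $S_n$ and, for a root $\alpha$ of $f+\tau$, there is
$$\beta\in\Z[\alpha]\setminus(\Z+\Z\alpha)\quad\text{with}\quad I:=[\Z[\alpha]:\Z[\beta]]\leq X^\delta.$$
Theorem~\ref{thm:gap} will follow quickly from:

\begin{proposition}\label{prop:segment}
One can choose $\gamma$ and $\delta$, depending only on $n$, so that for large $X$ every regular $f\in\cP(X)$ has at most $X^{3\gamma/4}$ exceptional integers.
\end{proposition}

Fix a regular $f$. For complex $t$ with $|t|\leq X$ we have $|\Delta(\tilde f+tX^{-n})|\gg X^{-\delta}$. Hence the roots $\alpha_1(t),\ldots,\alpha_n(t)$ of $f+t$ are holomorphic on this disc, where they satisfy
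\begin{equation}\label{eq:roots}
|\alpha_i|\ll X,\qquad |\alpha_i-\alpha_j|\gg X^{1-\delta/2}\ \ (i\neq j),\qquad |\Delta(f+t)|\gg X^{n(n-1)-\delta}.
\end{equation}
Over the disc, $\cC$ consists of $g$ disjoint sheets $x_i=\alpha_{\sigma(i)}(t)$ indexed by $\sigma\in S_n$. We write $G^\sigma$ for the restriction of a function $G$ to the sheet $\sigma$. By \eqref{eq:roots} we have $X^{-\delta}\leq|\rho^\sigma|\leq X^\delta$.

Let $\tau$ be exceptional and fix a corresponding $\beta=b(\alpha)$, where $b\in\Z[x]$ and $2\leq\deg b<n$. The ring $R_\tau=R/(t-\tau)$ is an order in the splitting field of $f+\tau$. Its complex embeddings $y\mapsto y^\sigma$ are the $g$ points of $\cC$ above $\tau$. In this field put
$$\lambda_\tau=\frac{b(x_1)-b(x_3)}{b(x_1)-b(x_2)},\qquad u_\tau=\lambda_\tau\rho.$$
Omitting the subscript $\tau$, we define
$$h=\sum_\sigma\log^+|\lambda^\sigma|,\qquad \kappa_\sigma=\max\{\log|\lambda^\sigma|,\ -\log|\lambda^\sigma|,\ -\log|1-\lambda^\sigma|\}.$$
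Let $\theta_\sigma$ be $\infty$, $0$, or $1$ according as the first, second, or third term attains the maximum; ties are broken arbitrarily.

\begin{lemma}\label{lem:lambda}
For every exceptional $\tau$ we have:
\begin{itemize}
\item[(a)] $\lambda\notin\Q$, $0\leq\kappa_\sigma\leq h$, and $\sum_\sigma\kappa_\sigma\geq3h-O(1)$.
\item[(b)] $Iu$ and $I/u$ lie in $R_\tau$.
\item[(c)] $h\geq\ell/2$, and $|u^\sigma/u^{\sigma'}|\geq X^{1/2}$ for some $\sigma,\sigma'$.
\item[(d)] $h\leq X^{O(1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), the transpositions $(2\,3)$ and $(1\,2)$ send $\lambda$ to $1/\lambda$ and $1-\lambda$. These three numbers cannot all be equal, so $\lambda\notin\Q$. It also follows that the sums of $\log^+|1/\lambda^\sigma|$ and of $\log^+|1/(1-\lambda^\sigma)|$ over $\sigma$ both equal $h$. At most one of the three terms defining $\kappa_\sigma$ exceeds $\log2$, and this proves (a).

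For (b), the elements $w_{ij}=(b(x_i)-b(x_j))/(x_i-x_j)$ lie in $R_\tau$. Comparing the discriminants of $\alpha$ and $\beta$ gives $\prod_{i<j}w_{ij}=\pm I$. Now (b) follows from $u=w_{13}/w_{12}$.

For (c), the second divided difference $w=(w_{13}-w_{12})/(x_3-x_2)$ lies in $R_\tau$. If it were $0$, then by Galois conjugation all the points $(x_i,b(x_i))$ would be collinear, which is impossible as $2\leq\deg b<n$. So
$$I(u-1)/(x_3-x_2)=Iw/w_{12}$$
is a non-zero algebraic integer, and one of its conjugates has absolute value at least $1$. By \eqref{eq:roots}, for this $\sigma$ we get $|u^\sigma|\geq X^{1-2\delta}$ and $|\lambda^\sigma|\geq X^{1-3\delta}$. If $\sigma'$ is such that $\lambda^{\sigma'}=1/\lambda^\sigma$, then $|u^{\sigma'}|\leq1$. This proves (c).

For (d) we use Gy\H{o}ry's theorem, in the form implied by \cite[Theorem~6.6.2]{EG17}: a monic integer polynomial of degree $n$ and discriminant $d\neq0$ has an integer translate whose coefficients are at most $\exp(O(|d|^n))$ in absolute value. The minimal polynomial of $\beta$ has discriminant $I^2\Delta(f+\tau)$, which has size $X^{O(1)}$. So the differences of its roots are at most $\exp(X^{O(1)})$ in absolute value. Their product has absolute value at least $1$, so they are also at least $\exp(-X^{O(1)})$. This proves (d).
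\end{proof}

Let $T$ be the least power of $1.01$ with $T\geq h$, and let $k_\sigma$ be the largest integer multiple of $T/(100g)$ not exceeding $\kappa_\sigma$. By Lemma~\ref{lem:lambda},
\begin{equation}\label{eq:class}
\ell/2\leq T\leq X^{O(1)},\qquad 0\leq k_\sigma\leq T,\qquad\sum_\sigma k_\sigma\geq2.9\,T.
\end{equation}
We put two exceptional integers in the same \emph{class} if they have the same $I$, $T$, $(k_\sigma)_\sigma$, and $(\theta_\sigma)_\sigma$. There are $O(X^\delta\ell)$ classes. If $P$ is the point above an exceptional $\tau$ on the sheet $\sigma$, we put $\lambda_P=\lambda_\tau^\sigma$.

The following determinant estimate is the main step. It is essential that its constant does not depend on $\epsilon$, $\delta$, $\gamma$, $m$, or $N$.

\begin{proposition}\label{prop:determinant}
There is $c_2=c_2(n)\geq1$ with the following property. Let $\tau_1,\ldots,\tau_m$ be distinct members of one class and let $S$ be the set of $gm$ points above them. Let $N\geq1$ and $0<\epsilon\leq1/100$, put
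$$M=mN,\qquad D=\lceil(\tfrac12+\epsilon)M\rceil,$$
and assume $\epsilon M\geq4T/\ell$. If the functionals \eqref{eq:functionals} are linearly independent, then
\begin{equation}\label{eq:main}
T\leq c_2\bigl((\epsilon+\delta+\gamma M+N-1)\ell+N\log M\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Put $K=\lceil2T/\ell\rceil$. Since $T/\ell\geq1/2$, we have
$$\epsilon M\geq 2,\qquad K\leq\epsilon M,\qquad D\leq(\tfrac12+2\epsilon)M.$$
Consider the matrix of the functionals with respect to the basis
$$(X^{-|e|}t^ax^e,\,0),\qquad(0,\,X^{-|e|}t^ax^e)$$
of $V_D\oplus V_D$. Its $gM$ rows are indexed by the triples $(j,\sigma,i)$. By assumption it has a non-zero $gM\times gM$ minor $W$, which we estimate from both sides.

\medskip
\emph{The lower bound.} We have $\partial x_k=-1/f'(x_k)$. So $\Delta(f+t)\,\partial$ preserves $R$, and $\Delta(f+t)^2\,\partial\rho/\rho\in R$. Apart from the factor $X^{-|e|}$, an entry in row $(j,\sigma,i)$ is $y^\sigma$, where $y$ is one of
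$$\partial^i(t^ax^e),\qquad-u_{\tau_j}\,\rho^{-1}\partial^i(\rho\,t^ax^e),$$
reduced modulo $t-\tau_j$. By induction on $i$ and Lemma~\ref{lem:lambda}(b), we have $I\Delta(f+\tau_j)^{2i}y\in R_{\tau_j}$.

Thus, apart from the column factors, the block of $g$ rows with a given $(j,i)$ is the product of the matrix $((x^e)^\sigma)_{\sigma,e}$ at $t=\tau_j$ with an integer matrix, divided by $I\Delta(f+\tau_j)^{2i}$. By \eqref{eq:basis} and \eqref{eq:roots}, the first matrix has determinant $\gg X^{E-g\delta/4}$ in absolute value. There are $M$ blocks. Each $e$ occurs in at most $2D$ columns, so the product of the column factors is at least $X^{-2DE}\geq X^{-(1+4\epsilon)ME}$. The remaining determinant is a non-zero integer. The factors $X^{ME}$ cancel, and we obtain
\begin{equation}\label{eq:lower}
M^{-1}\log|W|\geq-O\bigl((\epsilon+\delta+N-1)\ell+1\bigr).
\end{equation}

\medskip
\emph{The upper bound.} Divide row $(j,\sigma,i)$ by $\max\{1,|\lambda_{\tau_j}^\sigma|\}$. The product of these divisors is at most $e^{MT}$. Let $v_\sigma$ be $(1,0)$, $(1,-1)$, or $(0,1)$ according as $\theta_\sigma$ is $0$, $1$, or $\infty$. By the definition of $\kappa_\sigma$,
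\begin{equation}\label{eq:vector}
\frac{(1,-\lambda^\sigma_{\tau_j})}{\max\{1,|\lambda^\sigma_{\tau_j}|\}}=z_{j,\sigma}v_\sigma+O(e^{-k_\sigma})\qquad\text{for some $|z_{j,\sigma}|\leq1$.}
\end{equation}
The entry of the new row in the column $(A,B)$ is the dot product of \eqref{eq:vector} with $\partial^i(A^\sigma,\rho^\sigma B^\sigma)(\tau_j)$.

For each column we have $(A^\sigma,\rho^\sigma B^\sigma)=t^a\psi(t)$, where $a<D$ and $\psi$ is a pair of holomorphic functions of size $O(X^\delta)$ on $|t|\leq X$. Let $\psi_K$ be the Taylor polynomial of $\psi$ at $0$ of degree less than $K$. Since $2X^\gamma\leq X^{1/2}$, on the disc $|t|\leq2X^\gamma$ we have
$$|\psi-\psi_K|\ll X^{\delta-K/2}\leq X^\delta e^{-T}\leq X^\delta e^{-k_\sigma}.$$
Put $Q=N!\,X^\delta(2X^\gamma)^D$. Cauchy's estimate on $|t-\tau_j|\leq1$ shows that the row is the sum of a \emph{main row}, with entries
$$z_{j,\sigma}\,\partial^i\bigl(t^a\,v_\sigma\cdot\psi_K\bigr)(\tau_j)=O(Q),$$
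and an \emph{error row}, with entries $O(Qe^{-k_\sigma})$.

For a given $\sigma$, the polynomials $t^a\,v_\sigma\cdot\psi_K$ form a row vector of degree less than $D+K$ that does not depend on $(j,i)$. All $M$ main rows with this $\sigma$ lie in the span of its $D+K$ coefficient vectors. Now expand the determinant by multilinearity in the rows. Every non-zero term must use at least
$$M-D-K\geq(\tfrac12-3\epsilon)M\geq0.47M$$
error rows for each $\sigma$. Therefore
$$|W|\leq e^{MT}\,2^{gM}(gM)!\,O(Q)^{gM}\exp\Bigl(-0.47M\sum_\sigma k_\sigma\Bigr).$$
We have $0.47\cdot2.9>4/3$ and $\log Q\ll N\log M+(\delta+\gamma M)\ell$. So \eqref{eq:class} gives
$$M^{-1}\log|W|\leq-T/3+O\bigl((\delta+\gamma M)\ell+N\log M\bigr).$$
Together with \eqref{eq:lower}, this proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:segment}]
Put $\epsilon=1/(100c_2)$. We will choose constants $m_0$, $\Lambda$, $m_1$, $\gamma$, $\delta$ in this order, each depending only on $n$ and the earlier ones. We require $\delta\leq\epsilon$, so that
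\begin{equation}\label{eq:small}
c_2(\epsilon+\delta)\ell\leq T/5.
\end{equation}
We claim that every class has at most $2X^{\gamma/2}$ members. As there are $O(X^\delta\ell)$ classes, the proposition follows once $\delta\leq\gamma/8$.

\medskip
\emph{Case 1: $T\geq\Lambda\ell$.} Suppose the class has $m_0$ members. We take $\Lambda\geq m_0$ and apply Proposition~\ref{prop:determinant} with $m=m_0$ and $N=\lceil4T/(\epsilon m_0\ell)\rceil$. Then
$$\frac{4T}{\epsilon\ell}\leq M\leq\frac{8T}{\epsilon\ell}.$$
By \eqref{eq:class} we have $\log M\ll\ell$. Hence
$$(N-1)\ell+N\log M\ll\frac{T}{\epsilon m_0},\qquad\gamma M\ell\leq\frac{8\gamma T}{\epsilon}.$$
Choose $m_0$ large and require $\gamma$ to be small, so that both left-hand sides are at most $T/(5c_2)$. In view of \eqref{eq:small}, the inequality \eqref{eq:main} is then false. So the functionals are dependent, and Lemma~\ref{lem:interpolation} gives a morphism $\varphi$ with
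\begin{equation}\label{eq:unstable}
\sum_{P\in S}\nu_P-\deg\varphi\geq(\tfrac12+\epsilon)gM-O(1).
\end{equation}

If $\varphi$ is non-constant, the Riemann--Hurwitz formula gives $\sum_P\nu_P\leq2\deg\varphi+gm_0+O(1)$. Averaging this with the trivial bound $\sum_P\nu_P\leq gM$, we get
$$\sum_{P\in S}\nu_P-\deg\varphi\leq\tfrac12gM+O(m_0).$$
Since $\epsilon M\geq4\Lambda$, this contradicts \eqref{eq:unstable} when $\Lambda$ is large in terms of $m_0$.

So $\varphi$ is constant. For large $\Lambda$, \eqref{eq:unstable} shows that this constant equals $\lambda_P$ for more than half of the points $P\in S$. Then for some $j$, more than $g/2$ of the numbers $\lambda_{\tau_j}^\sigma$ coincide. The stabilizer of $\lambda_{\tau_j}$ in $S_n$ is therefore all of $S_n$, contrary to Lemma~\ref{lem:lambda}(a). Hence the class has fewer than $m_0$ members.

\medskip
\emph{Case 2: $T<\Lambda\ell$.} Suppose the class has more than $2X^{\gamma/2}$ members. We now take $N=1$ and $m=m_1$, where $m_1\geq4\Lambda/\epsilon$ is a large constant, and we require $c_2\gamma m_1\leq1/10$. The right-hand side of \eqref{eq:main} is at most $2T/5+c_2\log m_1$, so \eqref{eq:main} is false for large $X$. If $m_1$ is large enough, Lemma~\ref{lem:interpolation} shows that for every subset $\Sigma$ of the class with $m_1$ elements there is a morphism $\varphi$ such that
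\begin{equation}\label{eq:agree}
|\{P:\ t(P)\in\Sigma,\ \varphi(P)=\lambda_P\}|>\deg\varphi+\tfrac12g(m_1+1).
\end{equation}

Suppose $\varphi$ and $\varphi'$ satisfy \eqref{eq:agree} for sets $\Sigma$ and $\Sigma'$ with $|\Sigma\cup\Sigma'|\leq m_1+1$. Then they agree at more than $\deg\varphi+\deg\varphi'$ points, so $\varphi=\varphi'$. Thus $\varphi$ is unique, and by exchanging one element at a time we see that it does not depend on $\Sigma$. Its degree is at most $gm_1$. The assignment $P\mapsto\lambda_P$ commutes with automorphisms of $\C$, so uniqueness also shows that $\varphi$ is defined over $\Q$.

The $g$ points above an exceptional $\tau$ are Galois conjugate. So $\varphi(P)=\lambda_P$ holds at all of them or at none of them. By \eqref{eq:agree}, the second alternative occurs for fewer than $m_1$ members of the class. Hence $U=\rho\varphi$ is a non-zero element of $\Q(\cC)$ that specializes to $u_\tau$ for more than $X^{\gamma/2}$ members $\tau$. Its degree is bounded in terms of $n$ and $m_1$.

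Consider the coefficients of the characteristic polynomials of $IU$ and $I/U$ over $\Q(t)$. They are rational functions of bounded degree. By Lemma~\ref{lem:lambda}(b), their values at these $\tau$ are integers. These values have size $X^{O(\Lambda)}$, because $\bigl|\log|u_\tau^\sigma|\bigr|\leq T+\delta\ell$. By Lemma~\ref{lem:polynomial}, the coefficients are polynomials. So $U$ and $U^{-1}$ are integral over $\Q[t]$. Since $R\otimes\Q$ is integrally closed, $U$ is a unit of this ring.

Lemma~\ref{lem:units} and Lemma~\ref{lem:lambda}(c) now give $X^{1/2}\ll X^{c_1\delta}$, where $c_1$ does not depend on $\delta$. Taking $\delta<1/(2c_1)$ gives a contradiction, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\gamma$ and $\delta$ be as in Proposition~\ref{prop:segment}. By Gallagher's large sieve bound \cite{Gal73}, a cube of side $X$ in the space of coefficients contains $O(X^{n-1/2}\log X)$ polynomials whose Galois group is not $S_n$. The large sieve does not depend on the position of the cube. Covering $\cP(X)$ by such cubes, we find $O(X^{r-1/2}\log X)$ of these polynomials in $\cP(X)$.

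The polynomials $\tilde f$ form a grid of mesh at most $1/X$ in $[-1,1]^n$. So the proportion of $f$ that are not regular is at most a constant times the measure of $\{|\cD|\leq2X^{-\delta}\}\cap[-2,2]^n$. As $\cD$ is a non-zero polynomial, this measure is $O(X^{-c\delta})$ for some $c=c(n)>0$.

Finally, divide $\cP(X)$ into $O(X^{r-\gamma})$ segments, on each of which $a_1,\ldots,a_{n-1}$ are fixed and $a_n$ lies in an interval of length $X^\gamma$. Apply Proposition~\ref{prop:segment} to one regular member of each segment that has one. It follows that only $O(X^{r-\gamma/4})$ regular polynomials with Galois group $S_n$ fail to have the property in Theorem~\ref{thm:gap}. We finish the proof by replacing $\delta$ with $\min\{\delta,c\delta,\gamma/4\}$.
\end{proof}

\section{The density of monogenic fields}
For irreducible $f$, let $J(f)=[\cO_{K_f}:\Z[\alpha]]$. To pass from $\Z[\alpha]$ to $\cO_{K_f}$ we need to know that this index is usually small:

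\begin{lemma}\label{lem:index}
For every $0<\xi<1/2$ there is $\eta>0$ such that only $O_\xi(X^{r-\eta})$ irreducible $f\in\cP(X)$ have $J(f)>X^\xi$.
\end{lemma}

\begin{proof}
Put $\xi'=\xi/(4n)$. Since $J(f)^2\mid\Delta(f)$, Theorem~\ref{thm:BSW}(b) lets us assume that the radical of $J(f)$ is at most $X^{\xi'}$. If $J(f)>X^\xi$, then $J(f)$ has a divisor $d$ with $X^\xi<d\leq X^{\xi+\xi'}$, and the radical of $d$ is at most $X^{\xi'}$. Only $X^{o(1)}$ integers up to $X$ have a given radical, so there are $O_\xi(X^{2\xi'})$ possibilities for $d$.

As a polynomial in $a_n$, the discriminant has degree $n-1$ and leading coefficient $\pm n^n$. Factoring it over $\overline{\Q}_p$, we see that the condition $p^k\mid\Delta(f)$ confines $a_n$ to at most $n-1$ residue classes modulo $p^{j}$, where $j$ is the least non-negative integer with $(n-1)j\geq k-v_p(n^n)$. So the proportion of $f\in\cP(X)$ with $d\mid\Delta(f)$ is
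$$\ll n^{\omega(d)}d^{-1/(n-1)}\ll d^{-1/n},$$
where $\omega(d)$ is the number of distinct prime factors of $d$. Summing over $d$ gives a proportion $O_\xi(X^{2\xi'-\xi/n})=O_\xi(X^{-\xi/(2n)})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $\delta<1$ be as in Theorem~\ref{thm:gap}, and put $s=n(n-1)/2$ and $\xi=\delta/s$. By Lemma~\ref{lem:index} it suffices to count those $f$ with $J=J(f)\leq X^\xi$.

Suppose such an $f$ has the property in Theorem~\ref{thm:gap} and $\cO_{K_f}=\Z[\theta]$. Then $J\theta\in\Z[\alpha]$ and
$$[\Z[\alpha]:\Z[J\theta]]=J^{s-1}\leq X^\delta.$$
So $J\theta\in\Z+\Z\alpha$. Hence $\alpha$ lies in $(\Q+\Q\theta)\cap\Z[\theta]=\Z+\Z\theta$. After changing the sign of $\theta$ and translating it by an integer if necessary, we have $\alpha=a+b\theta$ with $0\leq a<b$. In other words,
\begin{equation}\label{eq:rescale}
f(x)=b^nF\Bigl(\frac{x-a}{b}\Bigr)\quad\text{with $F$ maximal and integers $0\leq a<b$.}
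\end{equation}

Conversely, every $f$ of the form \eqref{eq:rescale} defines a monogenic field and has $J(f)=b^s$. In particular $f$ determines $b$. It also determines $a$, since $(\alpha-a)/b$ is an algebraic integer, and hence it determines $F$. Up to an acceptable error, we must therefore count the triples $(a,b,F)$ with $b\leq Y:=X^{\xi/s}$ and $H(f)<X$.

The binomial theorem gives $|H(f(x+a))-H(f)|\leq na$, and we have $H(f(x+a))=bH(F)$. So the condition $H(f)<X$ follows from $H(F)<X/b-n$ and implies $H(F)<X/b+n$. By Theorem~\ref{thm:BSW}(a), the number of triples is
\begin{align*}
&\sum_{b\leq Y}b\left(\frac{2^n}{\zeta(2)}\Bigl(\frac Xb\Bigr)^r+O\Bigl(\Bigl(\frac Xb\Bigr)^{r-1/6}\Bigr)\right)\\
&\qquad=\frac{\zeta(r-1)}{\zeta(2)}\,2^nX^r+O\bigl(X^rY^{2-r}+X^{r-1/6}\bigr).
\end{align*}
This proves the theorem.
\end{proof}

\section{Further Questions}
The exponents produced by our proof are very small, and the argument uses the fact that all the differences of the roots of a typical $f\in\cP(X)$ have about the same size. This suggests the following:

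\begin{question}
\begin{itemize}
\item[(a)] How large can the bound $X^\delta$ on the index in Theorem~\ref{thm:gap} be made, if one only asks for an exceptional set of density zero?

\smallskip
\item[(b)] What is the order of magnitude of the number of $f\in\cP(X)$ that define a monogenic field but are not of the form \eqref{eq:rescale}?

\smallskip
\item[(c)] Is the density in Theorem~\ref{thm:density} the same when the polynomials are ordered by $\max_i|a_i|$?
\end{itemize}
\end{question}

\end{document}
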